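\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Holomorphic curvature and the constant $2/3$]{Pinched negative holomorphic curvature and the optimal constant $2/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Wu and Yau showed that the holomorphic sectional curvature $H$ can often do the work of the full sectional curvature. A compact K\"ahler manifold with $H$ negative, or quasi-negative, has ample canonical bundle \cite{WY1,WY2,TY,DT}, and a complete one with $H$ between two negative constants has a complete K\"ahler-Einstein metric \cite{WY3}. Ampleness has since been obtained for all compact hyperbolic manifolds \cite{OAI,QT}. In this paper we determine exactly how much control on $H$ is needed for two other basic facts of negative curvature, the theorems of Cartan-Hadamard and of H.~Wu.

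Call a K\"ahler metric \emph{$\delta$-pinched} if $-1\le H\le-\delta<0$. The sectional curvature of such a metric is at most $(2-3\delta)/4$ \cite{BiG} (see also \cite{Be}). Hence for $\delta\ge 2/3$ a complete simply connected $\delta$-pinched manifold is diffeomorphic to $\R^{2n}$, and it is Stein by H.~Wu's theorem \cite{Wu,GW}. We prove that \emph{neither conclusion holds for any $\delta<2/3$}, and that the failure is total. First, every Stein manifold of dimension at least three is diffeomorphic to a complete $\delta$-pinched one (Theorem~\ref{th:Stein}). Second, and this is our main result, in every dimension $n\ge2$ there is a complete simply connected $\delta$-pinched \emph{K\"ahler-Einstein} manifold on which \emph{every holomorphic function is constant} (Theorem~\ref{th:KE}).

For $\delta>1/2$ the bisectional curvature is negative, so this concerns Yau's question \cite{Yau} whether simply connected complete K\"ahler manifolds of negative bisectional curvature are Stein. The closest earlier work is that of Mohsen \cite{Mo}, who answered the question by constructing compact simply connected examples. Stein examples with interesting topology are given by Broder-Gaussier \cite{BrG}. These constructions give no effective control of the pinching. We use instead the complex handlebodies of Eliashberg \cite{El} and the metrics $-dd^c\log U$ of Klembeck \cite{Kl} and Cheng-Yau \cite{CY}. The new point is the shape of the handle. It passes slowly from the ball to the tube over a real ball, through a family of domains all of which are $2/3$-pinched. The Einstein condition is imposed at the end by means of \cite{WY3}.

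\section{Pinched holomorphic sectional curvature}

Below $2/3$, pinching puts no restriction on the topology of a Stein manifold:

\begin{theorem}\label{th:Stein}
Let $X$ be a connected Stein manifold of dimension $n\ge3$, and let $0<\delta<2/3$. Then $X$ contains a Stein open subset which is diffeomorphic to $X$ and carries a complete $\delta$-pinched K\"ahler metric.
\end{theorem}

We write $dd^c=\sqrt{-1}\,\partial\bar\partial$ and $H(v)=R(v,\bar v,v,\bar v)/|v|_\omega^4$. For a smooth real function $U$ on a complex $n$-manifold, put
\[
  \omega_U=-dd^c\log U\quad\text{on }\{U>0\}.
\]
The ball, $U=1-|z|^2$, has $H=-2$ and $\Ric=-(n+1)\omega_U$. In local coordinates let
\[
  \cM_U=\begin{pmatrix}U&U_{\bar j}\\ U_i&U_{i\bar j}\end{pmatrix},
  \qquad
  L_U(v)=U|v|^2_{\omega_U}=-U_{v\bar v}+\frac{|\partial U(v)|^2}{U}.
\]
This is Fefferman's matrix \cite{Fe}. If $g_{i\bar j}$ are the coefficients of $\omega_U$, then
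\begin{equation}\label{eq:det}
  \det\cM_U=(-1)^nU^{n+1}\det(g_{i\bar j}).
\end{equation}
We call $\cM_U$ \emph{Lorentzian} if it has one positive and $n$ negative eigenvalues. Where $U>0$ this means that $\omega_U>0$. Where $U=0$ it means that $dU\ne0$ and that $\{U>0\}$ is strictly pseudoconvex.

Fix an open, unitarily invariant set $\cO$ of algebraic K\"ahler curvature tensors on $\C^n$ which contains the tensor with $H\equiv-2$. We say that $U$ is \emph{good} (for $\cO$) if $\cM_U$ is Lorentzian wherever $U\ge0$, and the curvature of $\omega_U$ lies in $\cO$ wherever $U>0$. This is a pointwise condition. It is unchanged if $U$ is multiplied by $|h|^2$ with $h$ holomorphic and nowhere zero.

The proof of Theorem~\ref{th:Stein} uses three lemmas. The first says that goodness is an open condition up to the boundary.

\begin{lemma}\label{le:open}
At a point where $\cM_U$ is Lorentzian, consider the Hermitian form $\langle D,D'\rangle=D\overline{D'}U$ on holomorphic differential operators with constant coefficients. Let $D_v$ be the component of $\partial_v^2$ orthogonal to $1,\partial_1,\dots,\partial_n$, and let $\Theta_U(v)=\langle D_v,D_v\rangle$. If $U>0$ at the point, then
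\begin{equation}\label{eq:H}
  H(v)=-2+\frac{U\,\Theta_U(v)}{L_U(v)^2}.
\end{equation}
Consequently, if complex structures $J_\nu$ and functions $U_\nu$ converge smoothly to $J$ and $U$ near a point $p$ at which $U$ is good, then for large $\nu$ the function $U_\nu$ is good with respect to $J_\nu$ on a fixed neighborhood of $p$.
\end{lemma}

\noindent\emph{Proof of Lemma~\ref{le:open}.}
The Gram matrix of $1,\partial_1,\dots,\partial_n$ is $\cM_U$, so $D_v$ is defined. A change of coordinates alters $\partial_v^2$ at the point by an operator of order at most one, and $\partial_v^2\circ h$ equals $h\partial_v^2$ up to such an operator. Thus $\Theta_U/U$ is independent of the coordinates and is unchanged under $U\mapsto|h|^2U$. We may therefore assume that
\[
  \log U=-|z|^2+\tfrac14R_{i\bar jk\bar l}\,z^i\bar z^jz^k\bar z^l+O(|z|^5).
\]
Then $D_v=\partial_v^2$ and $\Theta_U(v)=2|v|^4+R(v,\bar v,v,\bar v)$, which is \eqref{eq:H}.

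For the second statement, recall that local $J_\nu$-holomorphic coordinates can be chosen to converge to $J$-holomorphic ones. The statement is then clear unless $U(p)=0$. In that case $-U_{v\bar v}+|\partial U(v)|^2/c$ is positive definite at $p$ for small $c>0$, so $L_U$ is uniformly positive definite near $p$. By \eqref{eq:H},
\begin{equation}\label{eq:bdry}
  |H+2|\le C\,U\,\big(1+|D^3U|^2+|D^4U|\big)
\end{equation}
near $p$, where $C$ and the neighborhood can be kept fixed under $C^2$-small changes of $U$. Since $H$ determines the curvature tensor, the lemma follows.
\qed

\medskip
The same positivity shows that $|d\log U|_{\omega_U}$ is bounded near a boundary point. Hence a metric on the interior of a compact manifold with boundary is complete if, near each boundary point, it equals $\omega_U$ for a good defining function $U$.

We now describe the local models of a handle of index $k$, where $1\le k\le n$. Write the points of $\C^n$ as $(w,\zeta,z)$, with
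\[
  w=t+\sqrt{-1}\,s\in\C,\qquad \zeta=x+\sqrt{-1}\,y\in\C^{k-1},\qquad z\in\C^{n-k}.
\]
A \emph{profile} is a smooth function $V(a,\xi)$ on $[0,1]\times[0,\infty)$ such that $\partial_\xi V<0$, $V(1,\xi)=1-\xi$, and each $V(a,\cdot)$ has a zero $\xi_a>0$ with $a^2\xi_a<2$. Its \emph{models} are
\begin{equation}\label{eq:models}
\begin{split}
  U_a&=a^2|w|\,V\Big(a,\frac{|w|-t+|y|^2}{a^2|w|}\Big)-|z|^2,\qquad 0<a\le1,\quad w\ne0,\\
  U_0&=V(0,s^2+|y|^2)-|z|^2 .
\end{split}
\end{equation}
Thus $U_1=t-|y|^2-|z|^2$ gives the ball in Siegel form, and for $k=n$ the function $U_0$ gives a tube over a real ball. For $a>0$ the set $\{U_a\ge0\}$ avoids the negative $w$-axis, so $\sqrt w$ is defined near it.

\begin{lemma}\label{le:basic}
For the profile $V=1-\xi$, every model has $\cM_{U_a}$ Lorentzian on $\{U_a\ge0\}$ and $-3\le H\le-2$ on $\{U_a>0\}$.
\end{lemma}

\noindent\emph{Proof of Lemma~\ref{le:basic}.}
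The case $a=1$ is the ball. For $0<a<1$ let $\kappa=1-a^2$ and $Z=(Z_1,Z')=(\sqrt{\kappa w},\zeta/\sqrt2)$. Then
\[
  U_a=t-\kappa|w|-|y|^2-|z|^2=\re P(Z)-|Z|^2-|z|^2,\qquad P(Z)=\kappa^{-1}Z_1^2+Z'\cdot Z'.
\]
This is the real quadratic form
\[
  (\kappa^{-1}-1)(\re Z_1)^2-(\kappa^{-1}+1)(\im Z_1)^2-2|\im Z'|^2-|z|^2
\]
on $\re Z_1>0$, so $\sqrt{U_a}$ is concave where $U_a>0$. For $a=0$ let $Z=(w,\zeta)/\sqrt2$ and $P(Z)=Z\cdot Z$. Then $U_0=1+\re P-|Z|^2-|z|^2$, and $\sqrt{U_0}$ is again concave.

In both cases $U=U_a$ has $U_{i\bar j}=-\delta_{ij}$ and $U_{vv}=P(v)$, and $U+|\partial U|^2>0$ on $\{U\ge0\}$. So $\cM_U$ is Lorentzian there, and \eqref{eq:H} reads
\[
  H(v)=-2-\frac{U}{U+|\partial U|^2}\cdot\frac{|P(v)|^2}{L_U(v)^2}.
\]
Concavity of $\sqrt U$ in the real direction $v+\bar v$ says that
\[
  2\re P(v)-2|v|^2\le\frac{(2\re\partial U(v))^2}{2U},
\]
whence $\re P(v)\le L_U(v)$. Multiplying $v$ by a unit complex number gives $|P(v)|\le L_U(v)$.
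\qed

\medskip
Let $W$ be a smoothly bounded domain in a complex $n$-manifold $(X,J)$. A closed totally real $k$-disc $\Delta\subset X\setminus W$ is \emph{normally attached} to $W$ if it meets $\partial W$ transversally and exactly in $\partial\Delta$, and $J(T\Delta)\subset T\partial W$ along $\partial\Delta$.

\begin{lemma}\label{le:handle}
Suppose that the models of index $k$ of some profile are all good. Let $\Delta$ be a $k$-disc normally attached to $W$, and let $W=\{U>0\}$ near $\partial\Delta$, with $U$ good. By changing $W$ and $U$ in an arbitrarily small neighborhood of $\Delta$, we can attach to $W$ a handle with core $\Delta$ in such a way that, on the changed part, the new domain has a good and arbitrarily small defining function which continues $U$.
\end{lemma}

\noindent\emph{Proof of Lemma~\ref{le:handle}.}
Lemma~\ref{le:open} will be used in the following way. To show that the members of a family of functions are eventually good, take any sequence of them, together with points at which they are nonnegative. It suffices to rescale the coordinates and the functions so that, along a subsequence, the points converge, and the complex structures and the functions converge smoothly with a good limit. Fix a smooth function $\chi:\R\to[0,1]$ which is $0$ on $(-\infty,1/2]$ and $1$ on $[1,\infty)$.

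\smallskip
\emph{Step 1. Joining the ball to the tube in $\C^n$.}
Choose $0<\theta<1$ with $a^2\xi_a<1+\cos\theta$ for all $a$, and let
\[
  D_1=\{|w|>2,\ |\arg w|<\pi-\theta\},\qquad D_2=\{t<3,\ |s|<\sin\theta\}.
\]
For small $\ve>0$ and for $R>16$, define functions $a,b,d$ of $w$ by
\begin{align*}
  a&=\ve+(1-\ve)\chi\Big(\frac{\log|w|}{\log R}\Big),\quad b=a^2|w|,\quad d=|w|-t &&\text{on }D_1,\\
  a&=\ve,\quad b=\ve^2\big(\chi(t)|w|+1-\chi(t)\big),\quad d=\chi(t)(|w|-t)+(1-\chi(t))s^2&&\text{on }D_2.
\end{align*}
The definitions agree on $D_1\cap D_2$, where $t>1$ and $|w|<4$. Put
\[
  F(w,\eta)=b\,V\Big(a,\frac{d+\eta}{b}\Big),\qquad U_*=F(w,|y|^2)-|z|^2 .
\]
For small $\ve$ we have $d/b>\xi_a$ on the boundary of $D_1\cup D_2$, so $\{U_*\ge0\}$ is closed in $\C^n$. Moreover
\begin{equation}\label{eq:ends}
\begin{aligned}
  F(w,\eta)&=t-\eta&&\text{for }w\in D_1,\ |w|\ge R,\\
  F(w,\eta)&=F_0(s^2+\eta)&&\text{for }w\in D_2,\ t\le1/2,
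\end{aligned}
\end{equation}
where $F_0(\xi)=\ve^2V(\ve,\xi/\ve^2)$.

We \textbf{claim} that $U_*$ is good if first $\ve$ is chosen small and then $R$ large. Over $D_2$, the function $d$ is $s^2$ times a positive function, so a point with $U_*\ge0$ has $|s|+|y|+|z|\le C\ve$. By translation invariance we may assume that it has $x=0$ and $t=t_0\in[0,3]$. Substitute $(t_0+\ve w,\ve\zeta,\ve z)$ and divide by $\ve^2$. As $\ve\to0$, a subsequence converges to
\[
  b_0V\big(0,(c_0s^2+|y|^2)/b_0\big)-|z|^2
\]
with constants $b_0,c_0>0$, and this is $U_0$ up to a linear change of coordinates and a constant factor. Now fix $\ve$. At a point over $D_1$ with $U_*\ge0$, $x=0$ and $|w|=\lambda$, substitute $(\lambda w,\sqrt\lambda\,\zeta,\sqrt\lambda\,z)$ and divide by $\lambda$. The point moves into a fixed compact subset of $\{|w|=1\}$, and the derivatives of $a$ become $O(1/\log R)$. As $R\to\infty$, a subsequence converges to a model $U_a$ with $\ve\le a\le1$. This proves the claim. From now on $\ve$ and $R$ are fixed.

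\smallskip
\emph{Step 2. Coordinates along $\Delta$.}
For $Z\in\C^k$ near $\R^k\setminus\{0\}$ we use the complexified polar coordinates
\[
  w=t+\sqrt{-1}\,s=\tfrac12\log(Z\cdot Z),\quad \zeta=e^{-w}Z,\quad x=\frac{\re\zeta}{|\re\zeta|},\quad y=\im\zeta .
\]
Here $\zeta$ lies on the complexification of $S^{k-1}$, while $x\in S^{k-1}$ and $y\in T_xS^{k-1}$. Let $\varrho=|y|+|z|$. We construct a smooth chart $(Z,z)\in\C^k\times\C^{n-k}$ around $\Delta$ in which $\Delta$ is the unit ball of $\R^k$, the difference between $J$ and the standard structure $J_0$ vanishes to second order along $\R^k$, and
\begin{equation}\label{eq:normal}
  U=t-G_x(y)-|z|^2+\cE,\qquad \cE=O(|w|^2+|w|\varrho+\varrho^3),
\end{equation}
near $\partial\Delta$, where $G$ is a Riemannian metric on $S^{k-1}$.

Parametrize a slight extension of $\Delta$ so that $\partial_tU=1$ along $\partial\Delta$. Choose a Hermitian metric on $TX$ along this disc which, on $\partial\Delta$, restricts to the Levi form $-dd^cU$ on $\ker\partial U$ and makes $\partial_t$ orthogonal to $\ker\partial U$. Use a unitary frame of the orthogonal complement of $T\Delta\oplus JT\Delta$ to thicken the disc to a totally real embedding of an open subset of $\R^k\times\R^{n-k}$. Extend this embedding to a map whose $\bar\partial$ vanishes to infinite order along $\R^n$ \cite{HW}. In the resulting chart $dU=dt$ along $\partial\Delta$, because $\Delta$ is normally attached. The quadratic part of $-U$ in $(y,z)$ has the form $G_x(y)+|z|^2+\re P_x(z)$, with $P_x$ a complex quadratic form. Indeed $G_x$, the mixed terms and the Hermitian term in $z$ are all determined by the Levi form. Finally replace $Z$ by $e^{-\chi(t+2)P_x(z)}Z$. This change is holomorphic up to $O(|z|^2)$, and near $\partial\Delta$ it replaces $w$ by $w-P_x(z)$. We obtain \eqref{eq:normal}.

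\smallskip
\emph{Step 3. The handle.}
Let $r>0$ be small. Where $w\in r(D_1\cup D_2)$, $|w|\le3Rr$ and $t\ge -r$ on $rD_2$, put
\[
  U^r=rF\big(w/r,\,G_x(y)/r\big)-|z|^2+\chi\Big(\frac{|w|}{2Rr}\Big)\cE .
\]
By \eqref{eq:ends} and \eqref{eq:normal}, $U^r=U$ for $w\in rD_1$ with $|w|\ge2Rr$. Along the disc, that is, for $t\le0$, put
\[
  U^r=rF_0(q_r/r)-|z|^2,\qquad q_r=r^{-\chi(t+2)}s^2+G_x(y)\quad(-2\le t\le0).
\]
Over the central part of the disc we continue $q_r$ as a function of $Z$ which is independent of $r$, vanishes to second order on $\R^k$, and has positive definite normal Hessian. By \eqref{eq:ends} the two definitions of $U^r$ agree for $w\in rD_2$, $-r\le t\le0$. They are used only on $\varrho^2\le C_0r$ and on $q_r+|z|^2\le C_0r$ respectively, with $C_0$ so large that $U^r<0$ where equality holds.

By \eqref{eq:normal}, the points of $\overline W$ near $\partial\Delta$ with $|w|\le3Rr$ satisfy $\varrho^2\le Cr$ and $t\ge-o(r)$. The part of the tube with $t\le-r$ is disjoint from $\overline W$, by \eqref{eq:normal} near $\partial\Delta$ and by compactness elsewhere. So we obtain a domain $W^r$ by deleting from $W$ the points near $\partial\Delta$ with $|w|\le2Rr$ and adding $\{U^r>0\}$. On the new part $U^r=O(r)$.

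To see that $U^r$ is good for small $r$, use $w$, $z$ and local holomorphic coordinates on the complexified sphere which are real on $S^{k-1}$. Around a point $(t_0,x_0)$ of $\Delta$, magnify $w-t_0$ by $1/\ell$ and the other coordinates by $1/\sqrt r$, where $r\le\ell\le\sqrt r$, and divide $U^r$ by $r$. The entries of $J-J_0$ are $O(r)$ with all derivatives in the magnified variables, and the change of frame multiplies them by at most $\sqrt r/\ell\le r^{-1/2}$. Hence $J\to J_0$ smoothly on compact sets. There are three cases.
\begin{itemize}
\item On the first region take $t_0=0$ and $\ell=r$. Then $\cE/r\to0$ smoothly, and the limit is $F(w,G_{x_0}(y))-|z|^2$.
\item At a point of the tube with $t=t_0\in[-2,0]$ take $\ell=r^{(1+\chi(t_0+2))/2}$. Since $\ell\log r\to0$, the limit is $F_0(s^2+G_{x_0}(y))-|z|^2$.
\item Over the central part magnify $(Z,z)$ by $1/\sqrt r$ instead. The limit is $F_0(Q(\im Z))-|z|^2$ with $Q$ a positive definite quadratic form.
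\end{itemize}
In each case the points with $U^r\ge0$ remain bounded, and after a real linear change of coordinates the limit coincides locally with $U_*$. So $U^r$ is good by Step~1.

Finally, the planar set $\{F(w,0)\ge0\}$ is a half-plane which narrows into a half-strip along the negative axis. Up to the error $\cE$, which is small after magnification, the new domain near $\partial\Delta$ is the family of star-shaped balls $\{|z|^2<rF(w/r,G_x(y)/r)\}$ in the variables $(y,z)$, parametrized by $w/r$ in this set and by $x\in S^{k-1}$. It continues as a tube around $\Delta$. Thus $\overline{W^r}$ is isotopic, by an isotopy supported near $\Delta$, to $\overline W$ with a handle of core $\Delta$ attached.
\qed

\medskip
\noindent\emph{Proof of Theorem~\ref{th:Stein}.}
Choose $\eta>0$ with $(2-\eta)/(3+\eta)>\delta$, and let $\cO=\{-3-\eta<H<-2+\eta\}$. By Lemma~\ref{le:basic}, Lemma~\ref{le:handle} applies for every $1\le k\le n$. We also use the following lemma of Eliashberg \cite{El}, in the form \cite[Lemma~3.1]{FS}: if $n\ge3$ and $1\le k\le n$, an embedded $k$-disc attached transversally to a relatively compact strictly pseudoconvex domain from outside is isotopic, through such discs, to a normally attached totally real one.

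Since $X$ is Stein, it is exhausted by compact domains $X_0\Subset X_1\Subset\cdots$, where $X_0$ is a ball and $X_{j+1}$ arises from $X_j$ by adding a collar and at most one handle, of index at most $n$. We construct compact domains $\overline{W_j}\subset X$ with good defining functions $U^{(j)}$, numbers $c_j\downarrow0$, and diffeomorphisms $\Phi_j$ of $X$ such that:
\begin{enumerate}
\item $K_j=\{U^{(j)}\ge c_j\}$ equals $\Phi_j(X_j)$, and $U^{(j)}$ has no critical value in $[0,c_j]$;
\item $U^{(j+1)}=U^{(j)}$ near $K_j$, $U^{(j+1)}<c_j$ outside $K_j$, and $\Phi_{j+1}=\Phi_j$ on $X_j$;
\item the distance from $K_j$ to $\partial K_{j+1}$ in $\omega_{U^{(j+1)}}$ is at least $1$.
\end{enumerate}
Start with a coordinate ball. Given the data of index $j$, the set $\overline{W_j}\setminus K_j$ is a collar. So after changing $\Phi_j$ outside $X_j$, we may assume that $\Phi_j(X_{j+1})$ is a regular neighborhood of $\overline{W_j}\cup\Delta$, where $\Delta$ is the core of the next handle. If its index is positive, make $\Delta$ normally attached by an ambient isotopy fixing $K_j$, and apply Lemma~\ref{le:handle} away from $K_j$. If the index is zero, add a coordinate ball with a small multiple of its standard defining function. If there is no handle, change nothing. This gives $W_{j+1}$ and $U^{(j+1)}$. Since $\omega_{U^{(j+1)}}$ is complete, (3) holds for small $c_{j+1}$, and the uniqueness of regular neighborhoods provides $\Phi_{j+1}$.

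The $\Phi_j$ converge to a diffeomorphism of $X$ onto $\Omega=\bigcup K_j$, and the $U^{(j)}$ converge to a positive function $U$ on $\Omega$. By (2), $-\log U$ is a strictly plurisubharmonic exhaustion, so $\Omega$ is Stein. By (3), $\omega_U$ is complete. A constant multiple of it is $\delta$-pinched.
\qed

\section{Pinched K\"ahler-Einstein metrics}

We turn to function theory. The next theorem shows that the constant $2/3$ cannot be lowered in H.~Wu's theorem, even if the metric is Einstein and one asks for just one nonconstant function.

\begin{theorem}\label{th:KE}
Let $n\ge2$ and $0<\delta<2/3$. There is a complete, noncompact, simply connected K\"ahler-Einstein manifold of dimension $n$ with
\[
  -1\le H\le-\delta
\]
on which every holomorphic function is constant.
\end{theorem}

Two more lemmas are needed. For $0<\eta<1$, let $\cO_\eta$ be the set of curvature tensors with
\[
  -\tfrac94-\eta<H<-\tfrac32+\eta,\qquad|\Ric+(n+1)\omega|<\eta .
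\]
The ratio of $3/2$ to $9/4$ is again $2/3$.

\begin{lemma}\label{le:profile}
For every $\eta$ there is a profile whose models of index $2$ are all good for $\cO_\eta$.
\end{lemma}

The profile comes from K\"ahler-Einstein surfaces of cohomogeneity one. The member $a=0$ is Calabi's metric on a tube \cite{Ca}; compare also Dancer-Strachan \cite{DS}. What we need is a sharp bound for their curvature.

\medskip
\noindent\emph{Proof of Lemma~\ref{le:profile}.}
\emph{Step 1. Reduction to $n=2$.}
Let $U=U'-|z|^2$, where $U'$ is a function of $(w,\zeta)$. Then $\langle D,D\rangle_U=\langle D,D\rangle_{U'}-|Dz|^2$, so the operators $\partial/\partial z_j$ split off as a negative definite summand. Hence $\cM_U$ is Lorentzian when $\cM_{U'}$ is, $|\det\cM_U|=|\det\cM_{U'}|$, and $\Theta_U(v)=\Theta_{U'}(v')$, where $v'$ is the projection of $v$. Since
\[
  L_U(v)=\max_{c\in\C}\big(-\langle\partial_v+c,\partial_v+c\rangle_U\big),
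\]
we also have $L_U(v)\ge L_{U'}(v')$, and so $\omega_U\ge\omega_{U'}$. By \eqref{eq:H}, the value of $H+2$ for $U$ is that for $U'$ times a factor in $[0,1]$. By \eqref{eq:det},
\[
  \Ric(\omega_U)+(n+1)\omega_U=-dd^c\log|\det\cM_U|=\Ric(\omega_{U'})+3\omega_{U'}.
\]
It is therefore enough to treat $n=2$.

\smallskip
\emph{Step 2. The Einstein equation.}
For $a>0$, the map $(w,\zeta)\mapsto w^{-1/2}(w+\zeta^2/2,\,1,\,\zeta/\sqrt2)$ is a local biholomorphism into the quadric $\lambda_1\lambda_2-\lambda_3^2=1$. The second argument $\xi$ of $V$ in \eqref{eq:models} is given there by
\[
  1-a^2\xi=\re(\lambda_1\bar\lambda_2)-|\lambda_3|^2 .
\]
The real orthogonal group of the quadric acts transitively on the level sets of $\xi$ with $0\le a^2\xi<2$, by Witt's theorem applied to $\re\lambda$ and $\im\lambda$. The factor $a^2|w|$ in \eqref{eq:models} is the squared modulus of a holomorphic function and can be dropped. Use the coordinates $z_1,z_2$ defined by
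\[
  \lambda_{1},\lambda_2=\sqrt{1+a^2z_2^2}\;e^{\pm\sqrt{-1}\,az_1},\qquad\lambda_3=az_2 ,
\]
in which the invariant volume form of the quadric is constant. With $\tau=z_1+\bar z_1$,
\[
  \xi=a^{-2}\big(1-|1+a^2z_2^2|\cos a\tau\big)+|z_2|^2 .
\]
This is smooth up to $a=0$, where it becomes $2(\re z_1)^2+2(\im z_2)^2$ and gives the model $U_0$. So for all $a\in[0,1]$ we must study the function $V(a,\xi)$ at the points with $z_2=0$ and $z_1=\tau/2\ge0$.

Put $S=a^{-1}\sin a\tau$, with $S=\tau$ for $a=0$. On $z_2=0$ we have $d\xi/d\tau=S$. Regard $f=-\log V$ there as a function of $\tau$, and set $p=f'$, $\phi=f''$, $g=p/S$. The K\"ahler potential is
\begin{equation}\label{eq:pot}
  f(\tau)+g\,|z_2|^2-gS'\re z_2^2+O(|z_2|^4).
\end{equation}
By invariance, the metric has $\Ric=-3\omega$ if $\phi g=e^{3f}$. We therefore solve
\begin{equation}\label{eq:ode}
  f'f''=Se^{3f},\qquad f(0)=f'(0)=0,\quad f''(0)=1.
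\end{equation}
In the variable $\xi$ this reads $(1-a^2\xi/2)f_\xi^2=\int_0^1e^{3f(\sigma\xi)}d\sigma$ with $f_\xi>0$. By contraction it has a unique solution near $\xi=0$, analytic in $(a,\xi)$. We continue the solution as long as it is finite and $S>0$; there $p,\phi>0$. For $a=1$ it is $f=-\log\cos\tau$, that is, $V=1-\xi$.

\smallskip
\emph{Step 3. The curvature bound.}
Let
\[
  A=\phi/p,\qquad Y=S'/S,\qquad q=g'/g=A-Y,\qquad m=p-q .
\]
We have $-Y'=S^{-2}=Y^2+a^2$, and \eqref{eq:ode} gives $\phi'/\phi=3p-q=2p+m$. Hence $A'=A(2p+m-A)$, and differentiating $m=p-A+Y$ twice yields
\begin{equation}\label{eq:m}
  m'=A(Y-2m)-S^{-2},\qquad m''=(2p+m-3A)\,m'+3mS^{-2}.
\end{equation}
Letting $\tau\to0$ in the first equation gives $m'(0)=(1-a^2)/4$, while $m(0)=0$.

From \eqref{eq:pot}, in the unit frame along the coordinate axes,
\[
  -R_{1\bar12\bar2}=\frac{q'}{\phi}=1-\beta,\qquad
  R_{1\bar21\bar2}=\frac{(gS')''-(\phi'/\phi)(gS')'}{\phi g}=E,
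\]
where
\[
  \beta=\frac{m'}{\phi},\qquad E=\frac{3m}{S\phi}.
\]
For the last equality, note that the numerator divided by $g$ is $S'(q'+2q^2-3pq-a^2)+3a^2Sm$, and that $q'+2q^2-3pq=3Ym+a^2$ by \eqref{eq:m}. Components with an odd number of indices $2$ vanish, by the symmetry $z_2\mapsto-z_2$. The Einstein equation gives $-R_{1\bar11\bar1}=-R_{2\bar22\bar2}=2+\beta$. So for a unit vector $v$,
\begin{equation}\label{eq:HKE}
  -H(v)=2+\beta-6\beta|v_1v_2|^2-2E\re(v_1^2\bar v_2^2).
\end{equation}

We \textbf{claim} that
\begin{equation}\label{eq:region}
  0\le\beta\le\tfrac14,\qquad 0\le E\le\tfrac12+\beta .
\end{equation}
By continuity we may assume $0<a<1$. Then $m$ and $m'$ are positive for $\tau>0$, because at a first zero of $m'$ equation \eqref{eq:m} would give $m''>0$. Thus $\beta,E>0$, and the first equation in \eqref{eq:m} implies
\begin{equation}\label{eq:mY}
  0<2m<Y\le1/S<A .
\end{equation}
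The second equation in \eqref{eq:m} and the definition of $E$ give
\[
  \beta'=\frac ES-3A\beta,\qquad E'=\frac{3\beta}{S}-(Y+2p+m)E .
\]
At $\tau=0$ we have $\beta=(1-a^2)/4$ and $E=3\beta$, so both upper bounds in \eqref{eq:region} are strict. Consider the first $\tau$ at which one of them becomes an equality. If $\beta=1/4$, then $E\le3/4$ and $\beta'\le\frac34(1/S-A)<0$. If $E-\beta=1/2$, then $3\beta\le E$ and
\[
  (E-\beta)'=3\beta\Big(A+\frac1S\Big)-E\Big(\frac1S+Y+2p+m\Big)\le-E\,(p+2m)<0 .
\]
Both are impossible, and the claim is proved.

Since $|v_1v_2|^2\le1/4$, the right side of \eqref{eq:HKE} lies in the convex hull of $2+\beta$ and $2-\beta/2\pm E/2$. By \eqref{eq:region},
\[
  -\tfrac94\le H\le-\tfrac32 .
\]

\smallskip
\emph{Step 4. Smoothing at the boundary.}
The function $V=e^{-f}$ satisfies $V'<0$ for $\tau>0$ and $V''=(Y-m)V'$. By \eqref{eq:mY}, which holds with weak inequalities for all $a$, it is concave in $\tau$, and the solution cannot pass $a\tau=\pi/2$. So $V$ reaches zero at some $\tau_a\le C$, and the corresponding $\xi_a$ satisfies $a^2\xi_a\le1$. Here and below the constants are independent of $a$, and $\tau$ is kept away from $0$. The functions $S$ and $-V'$ lie between positive constants. Since $2p+m-3A=-p+4m-3Y\le-p$ and $p=-V'/V$, equation \eqref{eq:m} gives $(m'/V)'\le C/V$. Therefore
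\[
  0\le m'\le CV(1+|\log V|),\qquad|m''|\le C(1+|\log V|).
\]
It follows that $V$, as a function of $\xi$, is of class $C^3$ up to $\xi_a$, and that its fourth derivative is $O(1+|\log V|)$, uniformly in $a$. In particular $\xi_a$ and the cubic Taylor polynomial $T_a$ of $V$ at $\xi_a$ depend continuously on $a$. By \eqref{eq:det} and \eqref{eq:ode} we have $\det\cM_V=1$, so $\cM_V$ is Lorentzian up to the boundary.

For small $\sigma>0$, replace $V$ by
\[
  T_a+\chi\big((\xi_a-\xi)/\sigma\big)(V-T_a).
\]
This function is smooth up to $\xi_a$, is $C^3$-close to $V$, and obeys the same bound on the fourth derivative. It differs from $V$ only where $\xi_a-\xi\le\sigma$, and there $|H+2|\le C\sigma|\log\sigma|$ by \eqref{eq:bdry}. So it is good for $\cO_\eta$ if $\sigma$ is small. For $a=1$ it is still $1-\xi$. Extend it beyond $\xi_a$ with negative derivative, continuously in $a$, and smooth the dependence on $a$ by a fine partition of unity, keeping $1-\xi$ at $a=1$. By Lemma~\ref{le:open} and compactness the models remain good.
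\qed

\begin{lemma}\label{le:stable}
For every $\eta'>0$ there is $\eta>0$ such that a complete K\"ahler $n$-manifold with curvature in $\cO_\eta$ also carries a complete K\"ahler-Einstein metric with $-\frac94-\eta'\le H\le-\frac32+\eta'$.
\end{lemma}

\noindent\emph{Proof of Lemma~\ref{le:stable}.}
We use \cite[Theorems 3 and 9]{WY3}. If $(X,\omega)$ is complete and $H$ lies between two negative constants, then $X$ has a complete K\"ahler metric $\omega'$ with $\Ric(\omega')=-(n+1)\omega'$ and $C^{-1}\omega\le\omega'\le C\omega$. Moreover every point is the center of a local biholomorphism from a fixed ball of $\C^n$, under which $\omega'$ pulls back to a metric uniformly equivalent to the Euclidean one and bounded in every $C^l$. All bounds depend only on $n$, $l$ and the two constants.

If the lemma fails, there are $(X_\nu,\omega_\nu)$ with curvature in $\cO_{1/\nu}$, and points $p_\nu$ at which $\omega'_\nu$ violates the conclusion. The bounded function $u_\nu=\log({\omega'_\nu}^n/\omega_\nu^n)$ satisfies
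\begin{equation}\label{eq:u}
  dd^cu_\nu=(n+1)(\omega'_\nu-\omega_\nu)+e_\nu,\qquad|e_\nu|_{\omega_\nu}<1/\nu .
\end{equation}
The Omori-Yau maximum principle, applied to $u_\nu$ and $-u_\nu$, gives $|u_\nu|\le C/\nu$. Pull everything back to the fixed ball centered at $p_\nu$. A subsequence of $\omega'_\nu$ converges smoothly to a metric $\omega_\infty$, and by \eqref{eq:u} the $\omega_\nu$ converge to $\omega_\infty$ as currents.

On the ball, the $\omega_\nu$ are uniformly equivalent to the Euclidean metric and have bounded curvature. So their injectivity radii are locally bounded below, and they have harmonic charts of uniform size with uniform $W^{2,s}$ bounds for each $s<\infty$ (see \cite[Chapter 11]{Pe}). Our holomorphic coordinates are harmonic functions for $\omega_\nu$, hence are bounded in $W^{3,s}$ in those charts. Thus $\omega_\nu$ is locally bounded in $W^{2,s}$ in the holomorphic coordinates too. It converges in $C^1$, and its curvature tensor converges weakly. The bounds on $H(\omega_\nu)$ pass to the limit and give $-9/4\le H(\omega_\infty)\le-3/2$. This contradicts the choice of $p_\nu$.
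\qed

\medskip
We can now build the manifold of Theorem~\ref{th:KE}.

\medskip
\noindent\emph{Proof of Theorem~\ref{th:KE}.}
Choose $\eta'>0$ with $(\frac32-\eta')/(\frac94+\eta')>\delta$, and let $\eta$ be given by Lemma~\ref{le:stable}. It suffices to construct a noncompact simply connected complex manifold $X$, with no nonconstant holomorphic function, which has a complete K\"ahler metric with curvature in $\cO_\eta$. We shall close up infinitely many linear discs of the unit ball $B\subset\C^n$ to compact curves, and then kill the fundamental group with handles of index $2$.

Take disjoint nonempty open subsets of $\mathbb P^{n-1}$, one for each $d\ge1$, and in the $d$-th a finite set which lies on no hypersurface of degree $d$. Let $e_1,e_2,\dots$ be unit vectors representing all these points. Then no nonzero homogeneous polynomial vanishes at every $e_j$. The sets
\[
  N_j=\{z\in B:\ |\langle z,e_j\rangle|>r_j\}
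\]
have disjoint closures provided each $r_j<1$ is close enough to $1$. Starting with $X_0=B$, we obtain $X_j$ from $X_{j-1}$ by replacing $N_j$ as follows.

Rotate so that $e_j$ is the first coordinate vector, write $z=(z_1,z')$, and fix $r_j<r_j'<1$. Choose a compact Riemann surface $C_j=\mathbb D/\Gamma$ in which the disc $\{|z_1|\le r_j'\}$ embeds. This is possible because surface groups are residually finite. Lift $\Gamma$ to $SU(1,1)\subset SU(n,1)$. Then $B/\Gamma$ is a ball bundle over $C_j$. It is a relatively compact domain, with real analytic strictly pseudoconvex boundary, in the vector bundle $(\mathbb D\times\C^{n-1})/\Gamma$. Let $P_j$ be the part of $B/\Gamma$ over $C_j\setminus\{|z_1|\le r_j\}$. Remove $\{|z_1|\ge r_j'\}\subset N_j$ from $X_{j-1}$, and glue in $P_j$ isometrically along $\{r_j<|z_1|<r_j'\}$.

The base of $P_j$ is an open Riemann surface, so its form $-dd^c\log(1-|z_1|^2)$ equals $dd^c\psi$ for a global function $\psi$. The metric of $P_j$ is thus $\omega_U$ for the good function
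\[
  U=e^{-\psi}\Big(1-\frac{|z'|^2}{1-|z_1|^2}\Big).
\]
The boundary at infinity of $P_j$ is a bundle with connected fiber $S^{2n-3}$. So a finite set of generators of $\pi_1(P_j)$ can be represented, up to free homotopy, by disjoint embedded circles in this boundary lying over $C_j\setminus\{|z_1|\le r_j'\}$. By the approximation theorems of contact geometry \cite[Chapters 6 and 7]{CE}, we may take them real analytic and tangent to $\ker\partial U$.

Along each such circle $\gamma$ we attach a disc, as in \cite{El}. The real dilations of the fibers move $\gamma$ through a real analytic totally real annulus, which is transverse to the boundary. Its tangent planes along $\gamma$ are carried by $J$ into the tangent spaces of the boundary. Complex vector bundles over a circle are trivial, so the annulus has a real analytic complex normal frame. Complexifying, we identify a neighborhood of $\gamma$ biholomorphically with a neighborhood of the unit circle of $\R^2\subset\C^n$, in such a way that the annulus goes to $\R^2$ and its outer half goes into the unit disc $\Delta$. Glue a thin neighborhood of $\Delta$ in $\C^n$ to a thin neighborhood of the closed ball bundle by this map. In the resulting complex manifold, $\Delta$ is normally attached.

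By Lemmas~\ref{le:profile} and~\ref{le:handle}, we can now attach a handle along each of the circles, keeping the curvature in $\cO_\eta$. We do so in disjoint neighborhoods, away from the gluing region and from the zero section. This turns $P_j$ into a simply connected manifold $P_j'$ and completes the construction of $X_j$.

Each $X_j$ is the interior of a compact manifold with boundary, with good local defining functions, so it is complete. We choose the $r_j$ inductively, with $r_j\to1$, so that the closure of $N_j$ misses the closed ball of radius $j$ about the origin in $X_{j-1}$. This compact ball is unchanged at all later steps. Hence the manifold $X$ obtained after all the replacements is complete and noncompact, and its curvature lies in $\cO_\eta$.

The manifold $X$ is the union of the convex open set
\[
  \{z\in B:\ |\langle z,e_j\rangle|<r_j'\text{ for all }j\}
\]
and the disjoint simply connected open sets $P_j'$, each of which meets the convex set in a connected set. By van Kampen's theorem, $X$ is simply connected.

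Finally, the disc $\{\lambda e_j:|\lambda|<r_j'\}$ and the zero section of $P_j$ together form a compact curve $C_j\subset X$ through the origin. A holomorphic function $h$ on $X$ is constant on every $C_j$. So each homogeneous term of positive degree in the Taylor series of $h$ at the origin vanishes at all the $e_j$, and is zero. Since $X$ is connected, $h$ is constant.
\qed

\begin{remark}
Together with the classical results recalled at the beginning, Theorem~\ref{th:KE} gives the following statement for every $n\ge2$. All complete simply connected $\delta$-pinched K\"ahler $n$-manifolds are Stein if and only if $\delta\ge2/3$. The same is true with ``contractible'' in place of ``Stein'', since the curves $C_j$ are nonzero in homology, and both statements remain true for K\"ahler-Einstein metrics. Our construction is essentially noncompact. It does not decide whether \emph{compact} simply connected examples, such as those of \cite{Mo}, can have pinching arbitrarily close to $2/3$.
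\end{remark}

\end{document}
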